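\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\M}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\cl}{cl}

\title{Matroids with positive basis density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which matroids of large rank $r$ and large corank have a positive proportion of their $r$-sets as bases? We prove that, around a random basis, every such matroid looks either uniform or like a bounded perturbation of a uniformly random matrix over a finite field. No representability or excluded-minor hypothesis is needed. It follows that the limiting Tur\'an basis density of every minor-closed class is $0$, $1$, or a rational multiple of $\prod_{i\ge1}(1-q^{-i})$ for a prime power $q$. We then determine this density exactly for matroids with no $U_{3,t}$-minor, for all large $t$.
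\end{abstract}

\section{Introduction}

The \emph{basis density} $d(M)$ of a rank-$r$ matroid $M$ is the proportion of its $r$-element sets that are bases. Uniform matroids have density $1$. Projective geometries over $\bF_q$, of any rank, have density at least
\[ \phi(q)=\prod_{i=1}^{\infty}(1-q^{-i}), \]
and Ellis, Ivan, and Leader \cite{EIL} used this to disprove the daisy conjecture. We show that these are essentially the only two sources of positive density.

For a minor-closed class $\cM$, let $\pi_{\cM}(r)$ be the limit as $n\to\infty$ of the largest density of an $n$-element, rank-$r$ member of $\cM$ (taken to be $0$ if there is none), and let $\pi(\cM)=\lim_{r\to\infty}\pi_{\cM}(r)$. For the class with no $U_{s,t}$-minor we write $\pi_{\M}(r,U_{s,t})$. Van der Pol, Walsh, and Wigal \cite{PWW} introduced these parameters and proved that $\lim_r\pi_{\M}(r,U_{2,q+2})=\phi(q)$ for prime powers $q$. They asked for the limit for other uniform matroids, and asked whether the densities of minor-closed classes have a classification like the Growth Rate Theorem \cite{GKW}. Our first main result gives such a classification for $\pi(\cM)$.

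\begin{theorem}\label{thm:classes}
Let $\cM$ be a minor-closed class of matroids.
\begin{enumerate}[$(i)$]
\item If $\cM$ contains every uniform matroid, then $\pi(\cM)=1$.
\item If it does not, but it contains all $\bF_q$-representable matroids for some prime power $q$, then $\pi(\cM)=c\,\phi(q)$ for one such $q$ and some rational $c\ge1$. In particular, $\pi(\cM)$ is transcendental and is at least $\phi(2)=0.2887\ldots$.
\item In all other cases, $\pi(\cM)=0$.
\end{enumerate}
\end{theorem}

For classes that exclude a rank-$2$ uniform matroid, $(iii)$ can also be obtained from the Growth Rate Theorem and the Lagrangian argument of \cite{PWW}.

Theorem~\ref{thm:classes} follows from a structure theorem for arbitrary matroids. A \emph{$q$-matroid} is a matroid $N$ whose ground set is a finite vector space $V$ over $\bF_q$ and whose flats are all subspaces. Its \emph{defect} is $b=\dim V-r(N)$, so $N$ arises from the vector matroid on $V$ by $b$ elementary projections. A \emph{model} of \emph{type} $(q,a,b)$ is a pair $(N,a)$, where $N$ is a $q$-matroid of defect $b$ and $a\ge0$ is an integer. Its \emph{rank} is $r=r(N)+a$. Given any elements labelled by vectors of $V$, declare a set $I$ independent if $|I|-r_N(I)\le a$, where $r_N(I)$ is the rank of its set of labels. This defines a matroid (a Higgs lift), which we call a \emph{blow-up} of the model. An $r$-set is independent exactly when its labels span $N$.

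To describe a matroid locally, choose a uniformly random basis $B$, and then random ordered $k$-sets inside and outside $B$. Contract the rest of $B$ and restrict to the $2k$ chosen elements. This random matroid is the \emph{$k$-view}. For a model of rank $r$, the $k$-view is obtained by giving $r+k$ elements independent uniform labels, conditioning on the first $r$ being a basis, and contracting the first $r-k$.

\begin{theorem}\label{thm:structure}
For all $k\ge1$ and $\eps>0$ there is an integer $C$ with the following property. If $M$ is a matroid with rank and corank at least $C$ and with $d(M)\ge\eps$, then the $k$-view of $M$ is within total variation distance $\eps$ of a mixture of $U_{k,2k}$ and the $k$-views of models of types $(q,a,b)$ with $q,a,b\le C$. These models may be taken to have arbitrarily large rank.
\end{theorem}

Earlier results that produce finite fields from abstract matroids have different hypotheses. The theorems of Geelen, Kung, and Whittle \cite{GKW} and of Geelen and Nelson \cite{GN} exclude a uniform minor, and find a projective geometry as some minor rather than describing the typical minor. The classification of homogeneous geometries by Cherlin, Mills, and Zilber (see \cite{Evans}) assumes a large automorphism group. We do not use these results.

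Our third main result concerns $U_{3,t}$, one of the cases proposed for further study in \cite{PWW}. Peji\'c \cite{Pejic} recently proved that $\lim_r\pi_{\M}(r,U_{s,t})=1-\Theta_s(t^{1-s})$. We show that his construction is exactly optimal when $s=3$ and $t$ is large.

\begin{theorem}\label{thm:U3t}
Let $t$ be sufficiently large, and let $Q$ be the largest prime power with $2Q+2<t$. Then
\[ \lim_{r\to\infty}\pi_{\M}(r,U_{3,t})=\prod_{i=2}^{\infty}(1-Q^{-i}). \]
\end{theorem}

Section~\ref{sec:prelim} collects facts about clones and models. In Section~\ref{sec:limit} we introduce an exchangeable limit object and prove our key tool, an equidistribution lemma for its flats. Section~\ref{sec:structure} uses this lemma to find the field. In Section~\ref{sec:classes} we deduce Theorems~\ref{thm:classes} and~\ref{thm:structure}, along with consequences for minors and daisies. Theorem~\ref{thm:U3t} is proved in Section~\ref{sec:U3t}, and Section~\ref{sec:open} lists what remains open.

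\section{Preliminaries}\label{sec:prelim}

We follow \cite{Oxley}, except that a matroid of finite rank may have a countably infinite ground set. Every permutation in this paper moves only finitely many elements.

\subsection{Clones}

A flat is \emph{cyclic} if it is a union of circuits. A set $I$ is independent if and only if $|I\cap F|\le r(F)$ for every cyclic flat $F$. Two elements are \emph{clones} if they lie in the same cyclic flats, or equivalently if transposing them is an automorphism \cite{GOVW}. Clones remain clones after a contraction. The restriction to a clone class is uniform, so an infinite clone class is a union of circuits and is spanned by each of its infinite subsets.

Suppose that every clone class of $M$ is infinite. For a finite set $J$, let $[J]$ be the closure of the union of the clone classes that meet $J$. This is the least cyclic flat containing $J$, and $x,y$ are clones exactly when $[x]=[y]$. Put $\rho(J)=r([J])$ and $\rho(y\mid x)=\rho(xy)-\rho(x)$. For $z\notin J$ we have
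\begin{equation}\label{eq:hull}
[J]_{M/z}=\cl_M([J]_M+z)-z.
\end{equation}
In particular, by submodularity, contraction cannot increase $\rho(y\mid x)$.

\begin{lemma}\label{lem:merge}
Suppose that every clone class of $M$ is infinite. If $x,y$ are clones in $M/z$ but not in $M$, then $[xy]=[xz]=[yz]$ and $\rho(y\mid x)\le1$ in $M$.
\end{lemma}
\begin{proof}
Clearly $z$ is not a loop. By \eqref{eq:hull}, contracting $z$ lowers $\rho(J)$ by one if $z\in[J]$, and otherwise leaves it unchanged. The numbers $\rho(x),\rho(y),\rho(xy)$ are all equal in $M/z$ but not in $M$, so $z\in[xy]$. Hence either $[x]=[xy]$, or $z\notin[x]$ and $\rho(xy)=\rho(x)+1$. In both cases $[xz]=[xy]$. The same holds for $y$.
\end{proof}

\begin{lemma}\label{lem:clones}
Let $M$ be a random matroid of finite rank on the disjoint union of a countably infinite set $S$ and $\{x_1,x_2,\dots\}$, whose distribution is invariant under permutations. Almost surely, every clone class has positive density in the sequence $(x_i)$, and these densities sum to $1$.
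\end{lemma}
\begin{proof}
Fix a finite set $I$ and $e\notin I$, and let $S'=(S+e)-I$. At most $|I|$ elements are coloops of $M|(\cl(I)\cap S')$, and all elements of $S'$ are equally likely to be among them. So almost surely $e$ is not. Taking $I+e$ to be a circuit, we see that almost surely every cyclic flat $F$ is spanned by $F\cap S$.

As the rank is finite, the intersection of the cyclic flats containing $x_i$ is an intersection of finitely many of them. It can therefore be described by a finite list of finite subsets of $S$. Label $x_i$ by the first such list in a fixed enumeration. Elements with the same label are clones. The labels form an exchangeable sequence in a countable set, so by de Finetti's theorem (see \cite{Aldous}) the labels that appear have positive densities summing to $1$. By invariance, the classes of elements of $S$ also have positive density.
\end{proof}

\subsection{Models}

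The \emph{sample} of a model $(N,a)$ is the infinite blow-up with independent uniform labels. Its \emph{density} $d(N,a)$ is the probability that $r(N)+a$ independent uniform vectors span $N$.

Our $q$-matroids are equivalent to those of \cite{JP}. The \emph{dual} of $N$ is the $q$-matroid $N^\perp$ on $V^*$ in which a subspace $D$ has rank $\dim D-r(N)+r_N(D^\perp)$. Its rank is the defect of $N$. A subspace $X$ spans $N$ exactly when $X^\perp$ is \emph{independent} in $N^\perp$, meaning that its rank equals its dimension.

Write $\phi_j(q)=\prod_{i=1}^j(1-q^{-i})$. For fixed integers $u$ and $j\ge\max(0,-u)$, the probability that $n+u$ independent uniform vectors of $\bF_q^n$ span a subspace of codimension $j$ tends to
\begin{equation}\label{eq:rank}
\frac{q^{-j(j+u)}\,\phi(q)}{\phi_j(q)\,\phi_{j+u}(q)}
\end{equation}
as $n\to\infty$, and these limits sum to $1$ (see \cite{FG}).

\begin{lemma}\label{lem:rational}
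If a sequence of models of a fixed type $(q,a,b)$ has ranks tending to infinity and convergent densities, then the limit is a rational multiple of $\phi(q)$.
\end{lemma}
\begin{proof}
Given its codimension $j$, the span of the random vectors is a uniform subspace, and it can span $N$ only if $j\le b$. By \eqref{eq:rank}, it suffices to show that, along a subsequence, the probability that $j$ random elements of $V^*$ are independent in $N^\perp$ has a rational limit for each $j\le b$.

Let $g_i$ be the least codimension of a flat of $N^\perp$ of rank at most $i$, so $g_b=0$. We may assume that each $g_i$ is constant or tends to infinity. Let $i$ be least with $g_i$ constant, and let $F$ be a rank-$i$ flat of codimension $g_i$. A flat not containing $F$ meets it in rank less than $i$, and so has codimension at least $g_{i-1}-g_i\to\infty$. Thus, with probability $1-o(1)$, every circuit among the $j$ random elements spans a flat containing $F$. In that case the elements are independent if and only if their nullity in $N^\perp/F$ is at most $i$. Finally, $N^\perp/F$ is given by a $q$-matroid on the $g_i$-dimensional space $V^*/F$, which is constant along a subsequence. The limit is therefore rational.
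\end{proof}

\section{Limit matroids}\label{sec:limit}

\subsection{Definition and existence}

Let $E=\bZ\cup\{x_1,x_2,\dots\}$, and put $A_k=\{k+1,k+2,\dots\}$ for $k\in\bZ$. Let $\cA$ be the countable family of subsets of $E$ that differ from $A_0$ in finitely many elements. We think of $A_0$ as a random $r$-set in a matroid of huge rank $r$. A \emph{limit matroid} $M$ is a random function $c\colon\cA\to\bZ_{\ge0}$ whose distribution is invariant under permutations of $E$, and which almost surely satisfies the following.
\begin{enumerate}[(L1)]
\item For each $A\in\cA$, the function $J\mapsto c(A)-c(A\cup J)$ on finite sets is the rank function of a matroid $M/A$ of rank $c(A)$ on $E-A$.
\item $c(A_k)=k$ for all large $k$.
\end{enumerate}
Write $\cl(A)=\{e: c(A+e)=c(A)\}$ and $M_k=M/A_k$, so that $M_{k-1}$ is obtained from $M_k$ by contracting the element $k$. The \emph{minors} of $M$ are the finite restrictions of the matroids $M/A$ that appear with positive probability. The \emph{density} of $M$ is $\bP(c(A_0)=0)$, and its \emph{$k$-view} is $M_k|\{1,\dots,k,x_1,\dots,x_k\}$ conditioned on $c(A_0)=0$. We call $M$ \emph{uniform} if almost surely every $M_k$ is uniform, and \emph{ergodic} if every permutation-invariant event has probability $0$ or $1$.

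Consider a sequence of finite matroids whose ranks and coranks tend to infinity and whose densities tend to $\pi>0$. Label the elements of a rank-$r$ term, in uniformly random order, by $1,\dots,r$ and an initial segment of a fixed enumeration of $E-A_0$. Let $c(A)$ be $r$ minus the rank of the elements with labels in $A$. Along a subsequence, $c$ converges in distribution in the compact space $(\bZ_{\ge0}\cup\{\infty\})^{\cA}$, and the limit is permutation-invariant. The event that the limit is finite and satisfies (L1) and (L2) is invariant, and contains the event $c(A_0)=0$. Conditioning on it and taking the ergodic decomposition gives ergodic limit matroids, which we call the \emph{components} of the sequence. After discarding a null set of them, we have:
\begin{enumerate}[(C1)]
\item some component has density at least $\pi$;
\item each minor of a component is a minor of all late terms of the subsequence;
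\item the $k$-views of the subsequence converge to a mixture of the $k$-views of the components.
\end{enumerate}

\subsection{Equidistribution of flats}

Let $\cF_k$ be the $\sigma$-field of events invariant under permutations of $E-A_k$. As $k\to\infty$, these decrease to the $\sigma$-field $\cI$ of invariant events. Superscripts, as in $\cF_k^x$ and $\cI^x$, mean that we use only permutations fixing the listed elements.

Given a random variable $\xi(y)$ attached to an element $y$, we define $\xi(y')$ by transposing $y$ and $y'$. If $\xi(y)$ is integrable and is invariant under permutations of all but finitely many of the $x_i$, then the averages of $\xi(x_i)$ converge almost surely and in $L^1$. We write $\int\xi\,d\mu$ for the limit. It is a conditional expectation of $\xi(x_i)$ for large $i$, so Fubini's theorem and monotone convergence apply. For example, if $\xi(k)$ is $\cF^x_{k-1}$-measurable, then $\int\xi\,d\mu=\bE[\xi(k)\mid\cF^x_k]$. For a set $F$, the number $\mu(F)$ is its density in the sequence $(x_i)$. By Lemma~\ref{lem:clones}, $\mu$ is a positive probability distribution on the clone classes of each $M_k$.

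We write $\wto$ for weak convergence in $L^2$. Each flat or clone class is specified by finitely many elements, and statements about weak convergence refer to a fixed one of the countably many specifications. Weak limits preserve any linear inequality that holds on a fixed event.

Informally, the next lemma says that an element selected using only $M_k$, for large $k$, is distributed among the flats of $M/A$ just as a random element is. The selection may be very unlikely at each individual $k$.

\begin{lemma}\label{lem:equi}
Let $x=x_1$. For each $n$ in a sequence tending to infinity, let $U_k=U_{k,n}$, for $k>n$, be nonnegative random variables with $\sum_kU_k\le1$. Put $h_k(k)=\bE[U_k\mid\cF^x_{k-1}]$, and let $\nu_n$ be the measure with density $\sum_kh_k(z)$ with respect to $\mu$. If $\bE[\sum_kU_k\mid\cI^x]\wto\Lambda$, then
\[ \nu_n(\cl(A))\wto\Lambda\,\mu(\cl(A))\qquad\text{for all $A\in\cA$ with $x\notin A$.} \]
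\end{lemma}
\begin{proof}
Let $S_n=\sum_kh_k(k)$ and $\Lambda_n=\nu_n(E)=\sum_k\bE[U_k\mid\cF_k^x]$. If $V_k$ denotes the $k$-th term of either sum, then since the $\sigma$-fields decrease,
\[ \bE\Big(\sum_kV_k\Big)^2\le2\sum_k\bE\Big[V_k\sum_{i\le k}V_i\Big]=2\sum_k\bE\Big[V_k\sum_{i\le k}U_i\Big]\le2. \]
Both sums are $\cF_n^x$-measurable, and $\bE[\psi\mid\cF_n^x]\to\bE[\psi\mid\cI^x]$ in $L^2$ for every $\psi\in L^2$. Hence $S_n\wto\Lambda$ and $\Lambda_n\wto\Lambda$.

Consider any subsequence along which $\nu_n(\cl(A))$ has a weak limit $\beta(A)$ for every $A$ avoiding $x$. Put $D(A)=\beta(A)-\Lambda\mu(\cl(A))$. We must show that $D=0$. Note that $|D|\le1$. A fixed permutation fixes $A_n$ pointwise for large $n$, so $D$ is equivariant under all permutations fixing $x$.

Fix $j\in\bZ$, let $k>n\ge j$, and let $z=x_2$. Transposing $z$ with $j$, and then $j$ with $k$, gives $\bE[h_k(z)D(A_j+z)]=\bE[h_k(k)D(A_{j-1})]$. So, with $\Delta(z)=D(A_j+z)-D(A_j)$,
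\begin{align}
\bE\int\Delta\,d\nu_n&=\bE[S_nD(A_{j-1})]-\bE[\Lambda_nD(A_j)]\notag\\
&\longrightarrow\bE\big[\Lambda\,(D(A_{j-1})-D(A_j))\big]=\bE\Big[\Lambda\int\Delta\,d\mu\Big].\label{eq:plant}
\end{align}
If $z$ is a loop of $M_j$, or lies in a parallel class of density zero, then $\Delta(z)=0$. If $z$ lies in a parallel class $P$ of positive density, then $\Delta(z)$ equals $\Delta(P)=\beta(P)-\Lambda\mu(P)$, where $\beta(P)$ is the weak limit of $\nu_n(P)$. List these classes in order of first appearance in $(x_i)$. The left side of \eqref{eq:plant} is $\bE\sum_P\Delta(P)\nu_n(P)$, and this tends to $\bE\sum_P\Delta(P)\beta(P)$. Indeed, each term converges, and the tails are uniformly small because $\sum_P|\Delta(P)|\le2$ and $\Lambda_n$ is bounded in $L^2$. The right side of \eqref{eq:plant} is $\bE\sum_P\Delta(P)\Lambda\mu(P)$. Subtracting gives
\[ \bE\sum_P\Delta(P)^2=0. \]
By equivariance, $D(A+z)=D(A)$ for all $A$ and $z$ avoiding $x$. Adding finitely many elements to $A$, we can reach a set whose closure is $E$, and there $D$ vanishes.
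\end{proof}

Taking $U_{n+1}=w(n+1)$, and all other $U_k$ zero, gives the following.

\begin{corollary}\label{cor:indep}
If $w(y)\in[0,1]$ is equivariant under all permutations fixing $x$, then almost surely $\int_Fw\,d\mu=\mu(F)\int w\,d\mu$ for every flat $F$ of every $M_k$.
\end{corollary}

\section{The structure of limit matroids}\label{sec:structure}

Throughout this section, $M$ is an ergodic limit matroid that is not uniform. We prove the following.

\begin{theorem}\label{thm:limit}
There is a prime power $q$ such that almost surely:
\begin{enumerate}[$(i)$]
\item for each $k$, the conditional distribution of $M_k$ given $\cF_k$ is that of the sample of a model $(L_k,a_k)$, where $L_k$ is a $q$-matroid whose only loop is $0$;
\item the type of $(L_k,a_k)$ is the same for all large $k$.
\end{enumerate}
\end{theorem}

By (L2), the model $(L_k,a_k)$ has rank $k$ for large $k$. By reverse martingale convergence and ergodicity, the densities and views of these models converge almost surely to those of $M$. Their finite blow-ups are minors of $M$.

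Write $[J]_k$ and $\rho_k$ for $[J]$ and $\rho$ in $M_k$, and let $m_k(x)$ be the density of the clone class of $x$ in $M_k$. Almost surely some $M_k$ has a non-spanning circuit, and so has a cyclic flat of density strictly between $0$ and $1$.

\begin{lemma}\label{lem:shrink}
Almost surely, $\mu([x]_k)\to0$ as $k\to\infty$.
\end{lemma}
\begin{proof}
Let $Y$ be the set of elements that lie in $[x]_k$ for all large $k$. By \eqref{eq:hull}, $\mu([x]_k)$ decreases to $\mu(Y)$. Corollary~\ref{cor:indep} gives $\mu(Y)=\mu(Y)\mu([x]_k)$. So if $\mu(Y)>0$, then $x$ lies in no proper cyclic flat of any $M_k$. Apply Corollary~\ref{cor:indep} again, to the set of all $x$ with $\mu(Y)>0$ and a proper cyclic flat of positive density. It shows that this set has density zero.
\end{proof}

\subsection{Merging clone classes}

Fix $l\ge2$ and $n$. For $k>n$, let $\mathcal S_k$ be the event that $x_1,\dots,x_l$ are all clones in $M_{k-1}$, while no two of them are clones in $M_k$. Put
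\[ U_k=m_n(x_1)^{1-l}\int 1_{\mathcal S_k}\,d\mu(x_2)\cdots d\mu(x_l),\qquad \alpha_n(l)=\bE\sum_{k>n}U_k. \]
Thus $U_k$ is the probability of $\mathcal S_k$ when $x_2,\dots,x_l$ are drawn from the clone class of $x_1$ in $M_n$. The events $\mathcal S_k$ are disjoint, so $\sum_kU_k\le1$. When $l=2$ the sum equals $1$, by Lemma~\ref{lem:shrink}.

\begin{lemma}\label{lem:join}
Let $\alpha=\limsup_n\alpha_n(l)$. Along a subsequence, there are random measures $\theta_n$ on tuples $(y_1,\dots,y_l,z)$, with total masses bounded in $L^2$, such that the following hold for each $j$.
\begin{enumerate}[$(a)$]
\item For $n\ge j$ and $\theta_n$-almost every tuple, $\rho_j(y_2\mid y_1)\le1$, and every cyclic flat of $M_j$ that contains two entries of the tuple contains them all.
\item $\theta_n(y_i\in G,\ z\in F)\wto\alpha\,\mu(G)\mu(F)$ for all $i$ and all flats $F,G$ of $M_j$.
\item If $l=2$, then $\theta_n(y_i\in P)\wto\mu(P)$ for all $i$ and all clone classes $P$ of $M_j$.
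\end{enumerate}
\end{lemma}
\begin{proof}
Put
\[ w_k(x_1,\dots,x_l,k)=\bE\big[1_{\mathcal S_k}\,m_n(x_1)^{1-l}\ \big|\ \cF_{k-1}^{x_1,\dots,x_l}\big], \]
and let $\theta_n$ have density $\sum_{k>n}w_k(y_1,\dots,y_l,z)$ with respect to $\mu^{l+1}$. This density is symmetric in the $y_i$. The $k$-th term vanishes unless the $y_i$ are clones in $M_k/z$ and no two are clones in $M_k$. So $(a)$ follows from Lemma~\ref{lem:merge} and \eqref{eq:hull}.

Integrating $w_k(x_1,\dots,x_l,k)$ over $x_2,\dots,x_l$ gives $\bE[U_k\mid\cF_{k-1}^{x_1}]$. So for fixed $y_1=x_1$, the resulting measure in $z$ is the measure $\nu_n$ of Lemma~\ref{lem:equi}. Pass to a subsequence along which $\alpha_n(l)\to\alpha$ and $\bE[\sum_kU_k\mid\cI^{x_1}]\wto\Lambda(x_1)$. By Lemma~\ref{lem:equi}, Corollary~\ref{cor:indep} and ergodicity,
\[ \theta_n(y_1\in G,\ z\in F)\wto\mu(F)\int_G\Lambda\,d\mu=\alpha\,\mu(F)\mu(G). \]
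This proves $(b)$. If $l=2$, then $\Lambda=1$, so the density $\nu_n(E)$ of the marginal of $y_1$ converges weakly to $1$. This proves $(c)$.
\end{proof}

\begin{lemma}\label{lem:ratio}
There is a largest integer $q\ge2$ with $\limsup_n\alpha_n(q)>0$. Almost surely, $\mu(F)\ge q\,\mu(G)$ for all nonempty cyclic flats $G\subsetneq F$ of every $M_j$.
\end{lemma}
\begin{proof}
Suppose that $\alpha=\limsup_n\alpha_n(l)>0$, as is the case for $l=2$. Let $g=\mu(G)$ and $f=\mu(F)$, so $0<g<f$. By Lemma~\ref{lem:join}, the tuples inside $F$ have limiting measure $\alpha f^2$, and those inside $G$ have limiting measure $\alpha g^2$. For each of the $l+1$ positions, the tuples inside $F$ with only that entry in $G$ have limiting measure $\alpha(gf-g^2)$. Hence
\[ (l+1)\,g(f-g)\le f^2-g^2, \]
so $lg\le f$. Since some $M_j$ has such a pair of flats, $l$ is bounded.
\end{proof}

We fix this $q$ for the rest of the section. We next separate off the Higgs lifts.

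\begin{lemma}\label{lem:lift}
Almost surely, each $M_k$ has a nonempty flat $Z_k$ such that the nonempty cyclic flats are exactly the flats containing $Z_k$. Let $a_k=r(Z_k)$, and let $N_k$ be $M_k/Z_k$ with the elements of $Z_k$ kept as loops. Then $N_{k-1}=N_k/k$, and $a_k$ is constant for large $k$.
\end{lemma}
\begin{proof}
We first show that $\rho_j(y\mid x)\le1$ always. Apply Lemma~\ref{lem:join} with $l=2$, and project $\theta_n$ to the pair of clone classes of $y_1,y_2$ in $M_j$. Along a further subsequence, the mass of each pair of classes has a weak limit. By $(c)$ no mass is lost, so these limits form a probability distribution $\theta$ with both marginals $\mu$, and the convergence extends to arbitrary sets of pairs. By $(a)$ and $(b)$, we have $\theta(y_1,y_2\in F)=\mu(F)^2$ for every cyclic flat $F$. By induction on the rank of $F$, it follows that $[y_1y_2]_j$ has the same distribution under $\theta$ as under $\mu^2$. Therefore
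\[ \bE\,\rho_j(x_2\mid x_1)=\bE\int\rho_j(y_2\mid y_1)\,d\theta\le1. \]
But $\rho_j(x_2\mid x_1)$ is nondecreasing in $j$, and is eventually at least $1$ by Lemma~\ref{lem:shrink}. So it never exceeds $1$.

Now let $z=k+1$ and $Z_k=[z]_{k+1}-z$. By \eqref{eq:hull}, $Z_k=[y]_k$ for any clone $y$ of $z$ in $M_{k+1}$. For every $x$, the bound $\rho_{k+1}(z\mid x)\le1$ gives $[z]_{k+1}\subseteq\cl_{M_{k+1}}([x]_{k+1}+z)$, so $Z_k\subseteq[x]_k$. The bound $\rho_k(x\mid y)\le1$ then gives $[x]_k=\cl_{M_k}(Z_k+x)$. This proves the first assertion. It also shows that $Z_{k-1}=\cl_{M_k}(Z_k+k)-k$. Hence $N_{k-1}=N_k/k$, and $a_{k-1}=a_k$ unless $k\in Z_k$.

Let $f_k=\mu(Z_k)=\bP(k\in Z_k\mid\cF_k)$. By Lemma~\ref{lem:shrink}, $f_k$ decreases to $0$. By Lemma~\ref{lem:ratio}, $f_{k-1}\ge2f_k$ if $k\notin Z_k$. So
\[ \sum_{k\ge1}\bE[f_k(1-f_k)]\le\sum_{k\ge1}\bE[f_{k-1}-f_k]\le1. \]
By the Borel--Cantelli lemma, only finitely many $k\ge1$ have $k\in Z_k$ and $f_k\le1/2$. So $a_k$ is eventually constant.
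\end{proof}

We keep the notation $f_k=\mu(Z_k)$. By Lemma~\ref{lem:lift}, a set is independent in $M_k$ exactly when its nullity in $N_k$ is at most $a_k$. The clone classes of $M_k$ are $Z_k$ and the parallel classes of $N_k$. Each has density at least $f_k$ by Lemma~\ref{lem:ratio}, so there are finitely many.

\subsection{Finding the field}

We next show that Lemma~\ref{lem:ratio} is nearly tight for low-rank flats of $N_k$, for most large $k$.

\begin{lemma}\label{lem:tight}
For all $d\ge1$ and $\delta>0$ there are arbitrarily large $K$ such that, with probability at least $1-\delta$, the flat $F$ of $N_K$ spanned by $x_1,\dots,x_d$ has rank $d$ and satisfies $\mu(F)\le(1+\delta)q^df_K$.
\end{lemma}
\begin{proof}
Let $x=x_1$. The clone class of $x$ in $M_{k-1}$ splits into clone classes of $M_k$, with relative densities $p_1\ge p_2\ge\cdots$. The probability that $q+1$ random members lie in distinct parts is at least $(\sum_{i>q}p_i)^q$, and its expectation is at most $\alpha_{k-1}(q+1)$. By the choice of $q$, it follows that $\sum_{i>q}p_i\to0$ in probability. A distribution on $q$ points has entropy at most $\log q$, so $W=m_k(x)/m_{k-1}(x)$ satisfies
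\begin{equation}\label{eq:entropy}
\bE\log\max\{W,1/(4q)\}\ge-\log q-o(1).
\end{equation}

Let $\eta_k=f_k/f_{k-1}$. By Lemma~\ref{lem:ratio}, $\eta_k\le1/q$ with probability $1-o(1)$. By invariance, the three ratios
\[ u=\frac{f_k}{\mu([x]_k)},\qquad v=\frac{f_{k-1}}{\mu([x]_{k-1})},\qquad w=\frac{\mu([x]_k)}{\mu([x]_{k-1})} \]
are distributed as $\eta_k$, $\eta_{k-1}$ and $\eta_{k-1}$, respectively. When all three are at most $1/q$, we have $W=w(1-u)/(1-v)$ and $(1-u)/(1-v)\ge1/2$, so
\[ \max\{W,1/(4q)\}\le\max\{w,1/(2q)\}\cdot\frac{1-u}{1-v}. \]
Let $\bar\eta_k$ be the point of $[1/(2q),1/q]$ nearest to $\eta_k$, and let $e_k=\bE\log(1-\min\{\eta_k,1/2\})$. Then \eqref{eq:entropy} gives
\[ 0\le-\bE\log(q\bar\eta_{k-1})\le e_k-e_{k-1}+o(1). \]
Since $e_k$ is bounded, the middle terms have Ces\`aro mean zero. So there is a sequence of values of $K$ along which $\eta_K,\dots,\eta_{K-d+1}$ all tend to $1/q$ in probability. This is the lemma with $K,\dots,K-d+1$ in place of $x_1,\dots,x_d$, which suffices by invariance.
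\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $d\ge4$, let $\delta$ be small in terms of $d$, and call a flat $F$ as in Lemma~\ref{lem:tight} \emph{good}. By Lemma~\ref{lem:ratio}, every rank-$i$ flat inside a good flat has density between $q^if_K$ and $(1+\delta)q^if_K$. So its parallel classes have density close to $(q-1)f_K$, and it has exactly $(q^i-1)/(q-1)$ of them. In particular, every plane in $F$ is a projective plane of order $q$. By the Veblen--Young theorem, $q$ is a prime power and $N_K|F$ simplifies to $\mathrm{PG}(d-1,q)$. Coordinates give a map $\psi_F$ from $\bF_q^d$ to the clone classes in $F$, with $\psi_F(0)=Z_K$. Let $\mu_F$ be the image of the uniform distribution under $\psi_F$.

By Lemma~\ref{lem:tight}, almost surely for all $d$ and $\delta$ there are arbitrarily large $K$ for which a $\mu$-random $d$-tuple spans a good flat with probability at least $1-\delta$. Fix such an outcome, fix $j$, and take such a $K>j$. Given that the tuple spans the good flat $F$, it is a nearly uniform ordered basis of $\mathrm{PG}(d-1,q)$. So the classes of its first two entries have distribution close to $\mu_F^2$ in total variation, when $d$ is large and $\delta$ is small. Hence, for each flat $G$ of $N_j$, the averages over $F$ of $\mu_F(G)$ and $\mu_F(G)^2$ are close to $\mu(G)$ and $\mu(G)^2$. As $N_j$ has finitely many flats, Chebyshev's inequality gives good flats $F$ for which $\mu_F(G)$ is arbitrarily close to $\mu(G)$ for all $G$ at once.

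Since $N_j$ is a contraction of $N_K$, each $\psi_F^{-1}(G)$ is a subspace, so $\mu_F(G)$ is a power of $1/q$. These powers accumulate only at $0$, and $\mu(G)>0$. So some $F$ has $\mu_F(G)=\mu(G)$ for all $G$. By M\"obius inversion, $\mu_F$ and $\mu$ then agree on the clone classes of $M_j$. Pull $N_j$ back along $\psi_F$ and factor out the subspace of loops. The result is a $q$-matroid $L_j$ satisfying $(i)$, because conditional probabilities given $\cF_j$ are limiting frequencies among tuples of the $x_i$.

For $(ii)$, it remains to show that the defect $b_k=-\log_qf_k-r(N_k)$ of $L_k$ is eventually constant. Call a non-loop $x$ of $N_k$ \emph{thick} if $\mu([x]_k)>qf_k$. Equivalently, its label spans a flat of $L_k$ of dimension at least $2$. Then $b_{k-1}=b_k$ unless $k$ is thick in $N_k$. Let $t_k$ be the density of the thick elements. By the Borel--Cantelli lemma, only finitely many $k\ge1$ are thick in $N_k$ and have $t_k<k^{-2}$. So it suffices to show that $t_K<K^{-2}$ for all large $K$.

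Fix $j$, and suppose that $t_K\ge K^{-2}$ for some $K>j$. Given $\cF_K$, let $v,v_{j+1},\dots,v_K$ be the labels of $x,j+1,\dots,K$ in $L_K$. The $q^{K-j}$ vectors $v+\sum_i\lambda_iv_i$ are uniform and pairwise independent. So with probability at least $1-K^2q^{j-K}$, one of them spans a rank-$1$ flat $P$ of dimension at least $2$. Let $G$ be the flat spanned by the $v_i$. If $v\notin G$, then $P\cap G=\{0\}$, and the flat spanned by $G$ and $v$ contains $G\oplus P$. Thus $x$ is a loop or is thick in $N_j$.

If $t_K\ge K^{-2}$ infinitely often with positive probability, then reverse martingale convergence and ergodicity show that, for every $j$, the element $x$ is almost surely a loop or thick in $N_j$. This contradicts Lemma~\ref{lem:tight} with $d=1$.
\end{proof}

\section{Minor-closed classes}\label{sec:classes}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The $k$-views of ergodic limit matroids lie in a finite-dimensional simplex. Choose finitely many such limit matroids whose $k$-views form an $\eps/3$-net for the rest. By Theorem~\ref{thm:limit}, each chosen view is $U_{k,2k}$, or is a limit of $k$-views of models of a fixed type with ranks tending to infinity. By (C3), every matroid with density at least $\eps$ and large enough rank and corank has its $k$-view within $\eps/3$ of a mixture of $k$-views of ergodic limit matroids. The theorem follows.
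\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Part $(i)$ is clear. If $\cM$ contains all $\bF_q$-representable matroids, then $\pi(\cM)\ge\phi(q)$. So suppose that $\pi(\cM)>0$ and that $\cM$ omits a uniform matroid. Take a sequence in $\cM$ with ranks and coranks tending to infinity and densities tending to $\pi(\cM)$. By (C1) and (C2), it has a non-uniform component with density at least $\pi(\cM)$.

Theorem~\ref{thm:limit} gives models $(L_k,a)$ of a fixed type $(q,a,b)$ and rank $k$, whose finite blow-ups lie in $\cM$ and whose densities converge to a limit that is at least $\pi(\cM)$. As $d(L_k,a)\le\pi_{\cM}(k)$, the limit equals $\pi(\cM)$. By Lemma~\ref{lem:rational}, it is a rational multiple of $\phi(q)$. Restricting $L_k$ to the linear span of a basis gives the vector matroid on $\bF_q^{k-a}$, and contracting $a$ elements labelled $0$ undoes the lift. So $\cM$ contains all $\bF_q$-representable matroids.

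Finally, Nesterenko \cite{Nesterenko} proved that the Eisenstein series $E_2,E_4,E_6$ take algebraically independent values at every algebraic $z$ with $0<|z|<1$. Since $E_4^3-E_6^2=1728z\prod_{i\ge1}(1-z^i)^{24}$, the number $\phi(q)$ is transcendental.
\end{proof}

The proof shows that every non-uniform component has projective geometry minors of all ranks. By (C2) and (C3), we obtain the following.

\begin{corollary}
Let $k\ge1$ and $\eps>0$, and let $M$ have sufficiently large rank and corank, with $d(M)\ge\eps$. Then either $M$ has a $\mathrm{PG}(k-1,q)$-minor for some $q$, or the $k$-view of $M$ is $U_{k,2k}$ with probability at least $1-\eps$.
\end{corollary}

We also obtain a consequence for hypergraphs. The \emph{daisy} $\cD_r(s,t)$ is the $r$-graph formed by adding a fixed set of $r-s$ new vertices to every edge of the complete $s$-graph on $t$ vertices. A matroid has a $U_{s,t}$-minor exactly when its bases contain $\cD_r(s,t)$ \cite[Corollary~2.3]{PWW}. So the Tur\'an density $\pi(\cD_r(s,t))$ is at least $\pi_{\M}(r,U_{s,t})$. Feng \cite{Feng} recently gave a construction that beats matroids in the limit when $(s,t)=(2,4)$. In fact they can always be beaten.

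\begin{corollary}
If $s\ge2$ and $t\ge s+2$, then $\lim_r\pi(\cD_r(s,t))>\lim_r\pi_{\M}(r,U_{s,t})$.
\end{corollary}
\begin{proof}
Binary matroids have no $U_{s,t}$-minor, so case $(ii)$ of Theorem~\ref{thm:classes} applies. Let $M$ be a large balanced blow-up of one of the models from its proof, with large rank $r$. An $r$-set whose labels span a subspace of codimension greater than $b+s$ has rank less than $r-s$. By \eqref{eq:rank}, the sets of rank less than $r-s$ therefore have density at least some $\gamma>0$ independent of $r$. Add to the bases of $M$ those of these sets that are bases of a randomly permuted copy of $M$. Two edges of a daisy differ in at most $s$ elements, so no daisy contains both an old and a new edge. The result is $\cD_r(s,t)$-free, and has expected density at least $(1+\gamma)d(M)$.
\end{proof}

\section{$U_{3,t}$}\label{sec:U3t}

In this section we prove Theorem~\ref{thm:U3t}. We first find large arcs in certain geometries of rank $3$, and then show that these geometries are minors of any limit matroid that beats the claimed bound.

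\subsection{Arcs}

We need a variant of the standard semi-random argument for hypergraphs of large girth; compare \cite{AKPSS,DP}.

\begin{lemma}\label{lem:nibble}
Let $0<\eps<1$ and $C>0$. For every sufficiently large $D$ there is an integer $g$ with the following property. Suppose that an $n$-vertex hypergraph has no Berge cycle of length at most $g$, that every edge has size at most $2(1-\eps)D$, and that $\sum_{B\ni v}|B|^2\le CD^2$ for every vertex $v$. Then some set of at least $(1-\eps)n/D$ vertices has at most two vertices in each edge.
\end{lemma}
\begin{proof}
Let $\gamma=\exp(-C(2/\eps)^3)$ and $D\ge2/(\eps\gamma)$. Let $T$ be large, and let $g=10T$. Each vertex $v$ independently chooses a round $\tau_v\in\{1,\dots,T,\infty\}$. An edge is \emph{full} once it has at least two accepted vertices, and $v$ is \emph{accepted} in round $\tau_v$ if no edge through $v$ is full at the start of that round. For $B\ni v$, let $p_B(v,i)$ be the probability that $B$ is full at the start of round $i$, given $\tau_v\ge i$. Under this conditioning, $v$ plays no part in earlier rounds. So the girth makes these events independent for the different edges through $v$. Put $s_v(i)=\prod_{B\ni v}(1-p_B(v,i))$, and define recursively
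\[ \bP(\tau_v=i)=\frac1{DT\,s_v(i)}. \]
Then $v$ is accepted in each round with probability exactly $1/(DT)$.

We show by induction on $i$ that $p_B(v,i)\le1-\eps/2$ and $s_v(i)\ge\gamma$, which also shows that the process is well defined. By induction, $\bP(\tau_v<i)\le1/(\gamma D)\le\eps/2$. By Markov's inequality, $B$ is full with probability at most $|B|/(2D)\le1-\eps$. This gives the first bound.

For $u\in B-v$, consider the event that $\tau_u<i$ and no edge through $u$ other than $B$ is full at the start of round $\tau_u$. By the first bound, its probability is at most $2/(\eps D)$. By the girth, these events are independent of each other and of $\tau_v$. Two of them must occur for $B$ to be full, so $p_B(v,i)\le(2|B|/(\eps D))^2$. Since $1-p\ge e^{-2p/\eps}$ for $p\le1-\eps/2$, we get $s_v(i)\ge\gamma$.

Finally, discard every vertex that is accepted in the same round as a neighbour. At most two accepted vertices remain in each edge. The expected number discarded is at most $nC/(\gamma^2T)$, which is less than $\eps n/D$ for large $T$.
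\end{proof}

From now on, $\eps=10^{-4}$. The \emph{index} of a subspace $H$ of $V$ is $R_H=|V|/|H|$.

\begin{lemma}\label{lem:arc}
Let $t$ be sufficiently large. Let $\cH$ be a family of subspaces of a finite $\bF_q$-space $V$ that partition its nonzero vectors, each of index at least $t/2-1$. Call two vectors a \emph{bad pair} if they lie in a common member of $\cH$, and suppose that a uniformly random pair is bad with probability $p\le4(1+\eps)/t^2$. Then there are $t$ vectors in $V\oplus\bF_q$ such that any three span a subspace $X\not\subseteq V$ for which $X\cap V$ lies in no member of $\cH$.
\end{lemma}
\begin{proof}
First suppose that some $H\in\cH$ has index $R\le(1+10\eps)t/2$. The probability $p'$ that a random pair is bad and not contained in $H$ satisfies $p'=p-R^{-2}\le30\eps R^{-2}$. Independently, choose two uniform vectors $v$ from each coset of $H$, and two uniform vectors $w$ from $V-H$. Consider the $2R+2\ge t$ vectors $(v,1)$ and $(w,0)$.

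Every triple contains some $(v,1)$. Each other member gives a vector $v'-v$ or $w$ in $V$, and the triple \emph{fails} if these two vectors form a bad pair. Given $v$, they are independent, and they never both lie in $H$. Relative to the uniform distribution on $V$, each $w$ has density at most $2$, and the densities of all the vectors $v'-v$ and $w$ sum to at most $3R$. So the triples containing a given $(v,1)$ have total failure probability at most $9R^2p'$, and those containing a given $(w,0)$ have total at most $2R\cdot2\cdot3R\,p'$. Hence the triples meeting any given triple have total failure probability at most $36R^2p'\le1/4$. This is the hypothesis of the asymmetric local lemma (see \cite{MR}), so with positive probability no triple fails.

Now suppose that all indices exceed $(1+10\eps)t/2$. Call the cosets of members of $\cH$ \emph{lines}, so any two points of $V$ lie on exactly one line. It suffices to find $t$ points $v$ with no three collinear, and to take the vectors $(v,1)$. Let $C=200/\eps$, let $D$ be a large constant, and let $g$ be given by Lemma~\ref{lem:nibble}. Sample $n=\lceil(1+5\eps)Dt\rceil$ independent uniform points of $V$. Note that $1/|V|\le p$ and $\sum_HR_H^{-2}\le2p$. We delete sample points of four kinds.

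First, delete repeated points. Their expected number is at most $n^2p=O(1)$.

For a sample point $v$, let $X_H$ count the other sample points in $v+H$. Then $\bE\sum_HX_H(X_H-1)\le2n^2p\le10D^2$. Second, delete $v$ if $5\sum_HX_H(X_H-1)>CD^2$. This has probability at most $\eps/4$.

Third, delete $v$ if some $X_H$ is at least $m=\lfloor2(1-\eps)D\rfloor$. As $X_H$ is binomial with mean at most $2(1-2\eps)D$, Chebyshev's inequality gives
\[ \bP(X_H\ge m)\le\frac{n^2R_H^{-2}}{m(m-1)}\,\bP(X_H\ge m-2)=O\Big(\frac{n^2R_H^{-2}}{D^3}\Big). \]
Summing over $H$, the probability of deletion is at most $\eps/4$ for large $D$.

Fourth, delete a point from each loose cycle of $j$ collinear triples on distinct lines, for $3\le j\le g$. We claim that the expected number of these is $o(t)$. The expected number of loose paths of $j-1$ triples is at most $n(n^2p)^{j-1}=O(t)$. A given line of index greater than $t\log t$ contains $o(1)$ further sample points in expectation, so the cycles using such a line contribute $o(t)$. Only $O(\log^2t)$ members of $\cH$ have index at most $t\log t$. Given a sequence of $j$ such directions, the first $j-1$ corners of the cycle can be chosen in $O(t)$ ways in expectation. They determine the last corner, which is sampled with probability at most $n/|V|=O(1/t)$. The claim follows.

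So for some sample at least $(1-\eps)n$ points remain. Form a hypergraph on them whose edges are their intersections of size at least three with lines. Two edges share at most one point, so a shortest cycle would give a loose cycle of triples. Since $(X+1)^2\le5X(X-1)$ for $X\ge2$, all hypotheses of Lemma~\ref{lem:nibble} hold. We obtain at least $(1-\eps)^2n/D\ge t$ points with no three collinear.
\end{proof}

\subsection{Cones}

Let $M$ be a non-uniform ergodic limit matroid. Call two models \emph{equivalent} if their samples have the same distribution. Equivalent models $(N,a)$ have the same rank, density and value of $a$, and their hyperplanes have the same indices. A model \emph{occurs} if, for some $k$, it is equivalent to $(L_k,a_k)$ with positive probability. As there are countably many models, almost surely every $(L_k,a_k)$ occurs.

Let $Y=(N,a)$, where $0$ is the only loop of $N$. Contracting an element labelled $v\ne0$ gives the model $Y/v=(N/\cl(v),a)$ on $V/\cl(v)$. If $a>0$, contracting an element labelled $0$ gives $Y/0=(N,a-1)$. If $Y$ occurs, then so do these contractions. The next lemma lets us also go up one rank.

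\begin{lemma}\label{lem:cone}
Every occurring model is equivalent to a model $(N,a)$, with $N$ on a space $V$ and with $0$ as its only loop, that has the following property. If $r(N)\ge1$, then there is a $q$-matroid $\hat N$ of rank $r(N)+1$ on $V\oplus\bF_q$ such that
\begin{enumerate}[$(a)$]
\item the finite blow-ups of $(\hat N,a)$ are minors of $M$, and
\item a subspace $X\not\subseteq V$ spans $\hat N$ whenever $X\cap V$ spans $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the $q$-matroid of the given model $Y$ has positive rank. Suppose that $Y$ is equivalent to $(L_k,a_k)$ with positive probability. Fix a typical outcome of $M$. For large $K$, the conditional probability of this event given $\cF_K$ is bounded away from zero, and $(L_K,a_K)$ has a fixed type with $a_K\ge a$. Write $L=L_K$, and let $W$ be its ground set.

If $G$ is the linear span of $K-k$ random vectors of $W$, then $(L/G,a)$ is equivalent to $Y$ with probability bounded away from zero. By \eqref{eq:rank}, this remains true if we also require $C=G^\perp$ to have bounded dimension. Given its dimension, $C$ is a uniform subspace of $W^*$. When $G$ does not span $L$, one member of a random basis of $C$ lies in the $L^\perp$-closure of the others. This is unlikely to happen while that closure has large codimension. So we can choose $G$ such that $(L/G,a)$ is equivalent to $Y$, and such that both $\dim C$ and the codimension of $\cl(C)$ are bounded independently of $K$. Here and below, closures are taken in $L^\perp$.

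For each subspace $D$ of $C$ and each $\eta\in C-\cl(D)$, choose a linear hyperplane of $W^*$ that contains $\cl(D)$ but not $\eta$. For large $K$, some $\xi\in\cl(C)-C$ lies in all of these boundedly many hyperplanes. Then $\eta-\xi\notin\cl(D)$ for all such $D$ and $\eta$. Let $G'=G\cap\ker\xi$. As $\xi\in\cl(C)-C$, we have $r(L/G')=r(L/G)+1$.

Let $X\supseteq G'$ be a subspace not contained in $\ker\xi$, and suppose that $X_1=(X\cap\ker\xi)+G$ spans $L$. We claim that $X$ spans $L$. This is clear if $G\subseteq X$. Otherwise $X^\perp=D+\langle\eta-\xi\rangle$, where $D=X^\perp\cap C$ and $\eta\in C$. Here $\eta\notin D$, because $\xi\notin X^\perp$. The subspace $D+\langle\eta\rangle$ lies in $X_1^\perp$, so it is independent, and $\eta\notin\cl(D)$. Thus $\eta-\xi\notin\cl(D)$, and $X^\perp$ is independent. This proves the claim.

Identify $\ker\xi/G'$ with $W/G$. Let $V$ be a complement there to the subspace of loops of $L/G$, and let $N=(L/G)|V$. Let $\hat N$ be the restriction of $L/G'$ to $V\oplus G/G'$. The claim gives $(b)$. For $(a)$, take a blow-up of $(L,a_K)$, and contract an $L$-basis of $G'$ together with $a_K-a$ elements labelled $0$.
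\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:U3t}]
The lower bound uses the construction of Peji\'c \cite{Pejic}, which is the model $(\bF_Q^{r-1},1)$. Its density is $\prod_{i=2}^r(1-Q^{-i})$. Any $r-3$ labels lie in a subspace of codimension $2$, and the $Q+1$ hyperplanes through that subspace cover the whole space. Among any $t>2Q+2$ further labels, three lie in one of these hyperplanes. So no blow-up has a $U_{3,t}$-minor.

For the upper bound, by (C1) and (C2) it suffices to bound the density of a non-uniform ergodic limit matroid $M$ with no $U_{3,t}$-minor. By Theorem~\ref{thm:limit}, it is enough to show that every occurring model $Y=(N,a)$ of rank $k\ge2$ satisfies
\begin{equation}\label{eq:goal}
d(Y)\le\prod_{i=2}^k(1-Q^{-i}).
\end{equation}
We use induction on $k$. Note that $a\le1$, since for large $K$ we have $a\le a_K$, and the copies of a non-loop of $L_K$ form a uniform matroid of rank $a_K+1$.

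Suppose first that $N$ has a hyperplane $H$ of index $R\le Q$. With probability $R^{-k}$, all $k$ random vectors lie in $H$ and fail to span. This proves \eqref{eq:goal} if $k=2$. If $k>2$, condition on the position and value $v$ of the first vector outside $H$. The earlier vectors are uniform in $H$, and the later ones are uniform in $V$. Replacing a uniform vector of $H$ by a uniform vector of $V$ cannot decrease the probability of spanning. Indeed, given the other vectors, the values that fail form either the empty set or a subspace, and a subspace has at least as large a density in $H$ as in $V$. Hence
\[ d(Y)\le(1-R^{-k})\max_{v\notin H}d(Y/v), \]
and \eqref{eq:goal} follows by induction.

Now suppose that every hyperplane of $N$ has index greater than $Q$. Each index is a prime power, and so is at least $t/2-1$. We show that $d(Y)<1-4(1+\eps)/t^2$. This implies \eqref{eq:goal}, because $Q=(1-o(1))t/2$ by the prime number theorem, and so $\prod_{i\ge2}(1-Q^{-i})=1-(4+o(1))/t^2$.

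The condition on indices passes to contractions, and $d(Y)\le\max_vd(Y/v)$. So we may assume that $k=2$ and that $(N,a)$ is as in Lemma~\ref{lem:cone}. Then $(\hat N,a)$ has rank $3$. If $a=1$, then $\{0\}$ is the hyperplane of $N$, so $|V|\ge t/2-1$. Take two copies of $(v,1)$ for each $v\in V$, and two copies of $(w,0)$ for one $w\ne0$. Any three of these span $\hat N$, which gives a $U_{3,t}$-minor of $M$, a contradiction. So $a=0$ and $r(N)=2$, and the hyperplanes of $N$ partition the nonzero vectors of $V$. If $1-d(Y)\le4(1+\eps)/t^2$, then Lemma~\ref{lem:arc} gives $t$ vectors any three of which span $\hat N$. This is again a contradiction.
\end{proof}

\section{Directions for future work}\label{sec:open}

\subsection{Other uniform minors}

We have not determined the limiting density for $s\ge4$. Lemma~\ref{lem:cone} and the induction above apply for every $s$, but we do not have a higher-rank version of Lemma~\ref{lem:arc}. We expect that the construction of \cite{Pejic} remains optimal.

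\begin{conjecture}
Let $s\ge4$, let $t$ be sufficiently large, and let $Q$ be the largest prime power with $(s-1)(Q+1)<t$. Then $\lim_r\pi_{\M}(r,U_{s,t})=\prod_{i\ge s-1}(1-Q^{-i})$.
\end{conjecture}

\subsection{Global structure}

Our proof of Theorem~\ref{thm:structure} uses compactness and gives no bound on $C$. It would be interesting to know how large a minor can be described in this way.

\begin{problem}
How quickly can $k$ grow with the rank and corank in Theorem~\ref{thm:structure}?
\end{problem}

\begin{thebibliography}{99}
\bibitem{AKPSS} M. Ajtai, J. Koml\'os, J. Pintz, J. Spencer, and E. Szemer\'edi. Extremal uncrowded hypergraphs. \emph{J. Combin. Theory Ser. A} 32, 1982.
\bibitem{Aldous} D. Aldous. Exchangeability and related topics. In \emph{Lecture Notes in Math.} 1117. Springer, 1985.
\bibitem{DP} M. Delcourt and L. Postle. Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings. arXiv:2204.08981.
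\bibitem{EIL} D. Ellis, M.-R. Ivan, and I. Leader. Tur\'an densities for daisies and hypercubes. \emph{Bull. Lond. Math. Soc.} 56, 2024.
\bibitem{Evans} D. M. Evans. Homogeneous geometries. \emph{Proc. London Math. Soc.} 52, 1986.
\bibitem{Feng} Z. Feng. An improved asymptotic lower bound for the Tur\'an densities of daisies. arXiv:2611.38695.
\bibitem{FG} J. Fulman and L. Goldstein. Stein's method and the rank distribution of random matrices over finite fields. \emph{Ann. Probab.} 43, 2015.
\bibitem{GKW} J. Geelen, J. P. S. Kung, and G. Whittle. Growth rates of minor-closed classes of matroids. \emph{J. Combin. Theory Ser. B} 99, 2009.
\bibitem{GN} J. Geelen and P. Nelson. Projective geometries in exponentially dense matroids. I. \emph{J. Combin. Theory Ser. B} 113, 2015.
\bibitem{GOVW} J. Geelen, J. Oxley, D. Vertigan, and G. Whittle. Totally free expansions of matroids. \emph{J. Combin. Theory Ser. B} 84, 2002.
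\bibitem{JP} R. Jurrius and R. Pellikaan. Defining the $q$-analogue of a matroid. \emph{Electron. J. Combin.} 25, 2018.
\bibitem{MR} M. Molloy and B. Reed. \emph{Graph Colouring and the Probabilistic Method}. Springer, 2002.
\bibitem{Nesterenko} Yu. V. Nesterenko. Modular functions and transcendence questions. \emph{Sb. Math.} 187, 1996.
\bibitem{Oxley} J. Oxley. \emph{Matroid Theory}. Oxford University Press, second edition, 2011.
\bibitem{Pejic} M. Peji\'c. On Tur\'an problems for hypercubes, daisies and hypergraph products. arXiv:2611.25244.
\bibitem{PWW} J. van der Pol, Z. Walsh, and M. C. Wigal. Tur\'an densities for matroid basis hypergraphs. arXiv:2502.03673.
\end{thebibliography}

\end{document}
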